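\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\SHS}{\mathrm{SH}^{S^1}\!(k)}
\newcommand{\Sm}{\mathrm{Sm}_k}
\newcommand{\Sus}{\Sigma^\infty}
\newcommand{\pSus}{\Sigma^\infty_+}
\newcommand{\Loop}{\Omega^\infty}
\newcommand{\et}{\textup{\'et}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Map}{Map}
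\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator*{\colim}{colim}

\title{A Lichtenbaum--Quillen theorem for motivic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of characteristic zero and finite cohomological dimension, and let $X$ be a smooth $k$-variety which is nilpotent as a motivic space. We prove that for every smooth $U$, the $p$-adic homotopy groups of the motivic mapping space $\Map(U,X)$ are computed by the \'etale homotopy type of $X$ in all degrees above a bound depending only on $k$, $\dim X$ and $\dim U$. In particular, in high degrees the $\A^1$-homotopy groups of $X$ with finite coefficients are those of a space of Galois homotopy fixed points, and over $\C$ algebraic and continuous mapping spaces have the same homotopy groups with finite coefficients. For an arbitrary $\A^1$-connected smooth variety we prove the corresponding result for a completion of Bousfield--Kan type.
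\end{abstract}

\tableofcontents

\section{Introduction}

Lichtenbaum and Quillen predicted that $p$-completed algebraic $K$-theory is an invariant of \'etale homotopy theory in all but finitely many degrees. This is now a consequence of the norm residue theorem \cite{Voe11}, see \cite{RO06}:

\begin{thm}[Lichtenbaum--Quillen conjecture]
Let $U$ be smooth over a field $k$ of characteristic zero and finite cohomological dimension. Then $K(U)^\wedge_p\to K^{\et}(U)^\wedge_p$ is an isomorphism on $\pi_i$ for all $i>\cd(k)+\dim U$.
\end{thm}

Algebraic $K$-theory is represented by the motivic space $\Z\times BGL$. The goal of this paper is to show that $BGL$ can be replaced by any nilpotent smooth variety. Mattis \cite{Mat24} constructed the $p$-completion $X^\wedge_p$ of a nilpotent motivic space and related it to the homotopy sheaves of $X$. We determine this completion in high degrees.

Fix a field $k$ of characteristic zero with $\cd(k)<\infty$. We view a smooth variety $X$ as a motivic space, so that $X(U)$ is the space of maps from $U$ to $X$ in the motivic homotopy category. The pro-$p$ \'etale homotopy type of $X_{\bar k}$, with its action of $G_k=\mathrm{Gal}(\bar k/k)$, defines a sheaf $X_\et$ on smooth $k$-schemes (Definition~\ref{def:et}). Its value at $k$ is the space of continuous homotopy fixed points of $G_k$. If $k=\C$, its value at $U$ is $\Map(U(\C),X(\C)^\wedge_p)$. Our main theorem is the following.

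\begin{thm}\label{thm:main}
For all $n,c\ge 0$ there is an integer $N=N(k,n,c)$ with the following property. Let $p$ be a prime, $X$ a pointed $\A^1$-connected smooth variety of dimension at most $n$, and $U$ a smooth scheme with $\cd(k)+\dim U\le c$. There is a natural factorization $X\to\widehat X\to X_\et$, independent of $U$, such that:
\begin{enumerate}
\item[(1)] All fibers of $\widehat X(U)\to X_\et(U)$ are $N$-truncated. One can take $N=-1$ if $c\le 1$, and $N=\max(n-2,-1)$ if $c\le 2$.
\item[(2)] If $X$ is nilpotent, then $\widehat X$ is the $p$-completion $X^\wedge_p$.
\item[(3)] If $X$ is nilpotent, then for all $f\in X(U)$, $r\ge1$ and $i\ge\max(N+3,3)$ the map
\[
\pi_i(X(U),f;\Z/p^r)\longrightarrow \pi_i(X_\et(U),f;\Z/p^r)
\]
is an isomorphism.
\end{enumerate}
\end{thm}
\begin{proof}
The sheaf $\widehat X$ is constructed in Definition~\ref{def:hat}. Part (1) is Corollary~\ref{cor:uniform}. Part (2) is Theorem~\ref{thm:conv}, and (3) follows from (1) and the last statement of that theorem.
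\end{proof}

There is no cellularity assumption on $X$ or $U$. For example, the theorem applies to every $\A^1$-simply connected smooth variety, whatever its motive. Taking $U=\operatorname{Spec}k$, it says that the higher $\A^1$-homotopy groups of the space of rational points of $X$ are those of the space of Galois sections. This can be read as a section conjecture for higher homotopy groups. Here are two further consequences.

\begin{cor}\label{cor:oka}
Let $X$ be a nilpotent smooth complex variety, $U$ a smooth complex variety and $f\in X(U)$. Then complex realization
\[
\pi_i(X(U),f;\Z/m)\longrightarrow\pi_i(\Map(U(\C),X(\C)),f;\Z/m)
\]
is an isomorphism for all $m\ge1$ and all $i$ above a bound depending only on $\dim X$ and $\dim U$.
\end{cor}

\begin{cor}\label{cor:local}
Let $k$ be a finite extension of $\mathbb Q_\ell$ and $X$ a nilpotent smooth $k$-variety. For $i\ge\max(\dim X,3)$ and $m\ge 1$, multiplication by $m$ on $\pi_i^{\A^1}(X)(k)$ has finite kernel and cokernel.
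\end{cor}
\begin{proof}[Proof of both corollaries]
See Section~\ref{sec:appl}.
\end{proof}

The Postnikov tower does not lead to such a result. It has infinitely many layers, and each of them may fail \'etale descent in its own degree. We use instead a tower in which the \emph{weight} of the layers increases. Write $H$ for the functor which sends an $S^1$-spectrum to the spectrum underlying its motive.

\begin{thm}\label{thm:introtower}
Let $X$ be a pointed $\A^1$-connected smooth variety. There is a natural tower of principal fibrations $\cdots\to P_2\to P_1\to P_0=*$ under $X$, whose $j$-th fiber is $\Loop HE_j$ for a $j$-effective $S^1$-spectrum $E_j$. For each $w$, the spectrum $E_j$ is built in finitely many steps from varieties of bounded dimension and $w$-effective spectra.
\end{thm}
\begin{proof}
Combine Proposition~\ref{prop:conn-tame} and Theorem~\ref{thm:tower}.
\end{proof}

We set $\widehat X=\lim_j(P_j)^\wedge_p$. By the norm residue theorem, the layers with $j\ge c$ satisfy \'etale descent on $U$ after completion. The finiteness statement bounds the error in each of the remaining layers. This finiteness is the main point, and it comes from the geometry of symmetric powers.

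\begin{rmk}
For non-nilpotent $X$, Theorem~\ref{thm:main} is a statement about $\widehat X$. We do not prove that $\widehat X$ agrees with $X^\wedge_p$ in that case. We also do not make $N$ explicit for $c\ge3$.
\end{rmk}

The closest earlier results are the following. Stably, Levine \cite{Lev14} compared motivic and classical homotopy groups over algebraically closed fields using the slice tower, and our strategy is modelled on his. Bachmann, Elmanto and {\O}stv{\ae}r \cite{BEO} identified \'etale localization with Bott inversion, and an unstable periodicity result of this kind appears in \cite{ABH22}. Mattis \cite{Mat25} proved that the $p$-completed \'etale sheafification of a $2$-effective $2$-connective motivic space is rigid. Unstable resolutions of motivic spaces are studied in \cite{BEM}; see also the survey \cite{ABH26}. We know of no earlier bound on the failure of \'etale descent for general unstable targets.

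Several ingredients are adapted from elsewhere. The inductive step of the tower is Dror Farjoun's \cite{DF}. The use of symmetric powers to gain effectivity is due to Voevodsky \cite{Voe04} and was developed in \cite{ABH23}. Corollary~\ref{cor:unit} is an $S^1$-stable form of Voevodsky's computation of the zero slice; compare \cite{Lev10}. Lemma~\ref{lem:strat} is a variant of a lemma of Totaro recorded in \cite{Got}, and Proposition~\ref{prop:conn-tame} is a Bloch--Srinivas argument.

\subsection*{Outline}
Section~\ref{sec:eff} introduces the finiteness condition, which we call tameness. In Section~\ref{sec:sym} we show that it is inherited by infinite loop spaces of motives, and in Section~\ref{sec:tower} we build the tower. Section~\ref{sec:stable} contains the estimates for its layers. We identify the limit of the tower in the Nisnevich topology in Section~\ref{sec:conv}, and in the \'etale topology in Section~\ref{sec:etale}. The results which we quote are stated in Appendix~\ref{app}.

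\subsection*{Notation}
We write $\Sm$ for the category of smooth separated $k$-schemes of finite type, $\SHS$ for motivic $S^1$-spectra, and $T=(\PP^1,\infty)$. Sheaves are Nisnevich sheaves of anima on $\Sm$ unless stated otherwise. The functors $\Sus$ and $\pSus$ from (pointed) presheaves to $\SHS$ include motivic localization. We write $E/p$ for the cofiber of $p$ on $E$, and $c(U)=\cd(k)+\dim U$. The functor $H\colon\SHS\to\SHS$ is the composite of the motive functor to $\mathrm{DM}^{\mathrm{eff}}(k,\Z)$ with its right adjoint.

\subsection*{Conventions}
An object is $n$-connective if $\pi_i=0$ for $i<n$, and a spectrum is $N$-truncated if $\pi_i=0$ for $i>N$. A map of anima is $N$-truncated if all its fibers are; for $N=-1$ this means an inclusion of components. We say that $E$ is \emph{filtered by} $E_1,E_2,\dots$ if it is the colimit of a sequence starting at $0$ with these successive cofibers. A separated $k$-scheme of finite type is identified with the presheaf it represents on $\Sm$. Finally, $\pi_i(-;\Z/m)$ denotes pointed homotopy classes of maps from $S^{i-1}\cup_m e^i$.

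\section{Effective $S^1$-Spectra}\label{sec:eff}

We use Morel's results (Theorem~\ref{bg:morel}) without further mention.

\subsection{Effectivity and Infinite Loop Spaces}

\begin{defn}
A spectrum is \emph{$w$-effective} if it lies in the localizing subcategory generated by the $\Sus(\Gm^{\wedge w}\wedge V_+)$ with $V$ smooth and affine. We write $L_w$ for the localization which annihilates these spectra.
\end{defn}

The tensor product of an $a$-effective and a $b$-effective spectrum is $(a+b)$-effective. Hence $L_w(E\otimes E')\simeq L_w(L_wE\otimes L_wE')$. As the generators are compact, $L_w$ preserves colimits.

\begin{lem}\label{lem:gen}
If $E$ is connective, then so is $L_wE$, and the fiber of $E\to L_wE$ lies in the class generated under colimits and extensions by the $\Sus(\Gm^{\wedge w}\wedge V_+)$. In particular, this class contains every connective $w$-effective spectrum.
\end{lem}
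\begin{proof}
Form $E\to E'$ by coning off all maps from nonnegative suspensions of the generators, and repeating this countably often. Then $E'$ is connective, and the fiber lies in the stated class. The spectrum $\underline{\mathrm{Hom}}(\Gm^{\wedge w},E')$ is connective, and by construction its homotopy sheaves vanish in nonnegative degrees. So it is zero, and $E'=L_wE$.
\end{proof}

\begin{lem}\label{lem:bar}
Let a presheaf of monoids $G$ act on $P$, with homotopy quotient $B$. Then $\pSus B$ is filtered by the spectra $\pSus P\otimes(\Sus G)^{\otimes s}[s]$, $s\ge0$, naturally in $(G,P)$.
\end{lem}
\begin{proof}
This is the skeletal filtration of the bar construction $P\times G^\bullet$.
\end{proof}

For a $1$-connective $F\in\SHS$ we put $\Gamma(F)=\Sus\Loop F$. A \emph{principal $F$-fibration} is the fiber $P\to B$ of a pointed map $B\to\Loop(F[1])$. In this case $B$ is the quotient of $P$ by $\Loop F$, so Lemma~\ref{lem:bar} applies. In particular,
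\begin{equation}\label{eq:bar}
\Gamma(F[1])\ \text{ is filtered by }\ \Gamma(F)^{\otimes s}[s],\quad s\ge1.
\end{equation}

\begin{lem}\label{lem:gamma}
Let $F$ be $n$-connective, and let $n,w\ge1$. Then $\Gamma(F)$ is $n$-connective, and the fiber of the counit $\Gamma(F)\to F$ is $2n$-connective. Moreover, $F$ is $w$-effective if and only if $\Gamma(F)$ is, and in this case the fiber of the counit is $2w$-effective.
\end{lem}
\begin{proof}
The first claim holds because $\Loop F$ is $n$-connective. We have $F\simeq\colim_a\Gamma(F[a])[-a]$, as this is true on stalks before motivic localization. By \eqref{eq:bar}, the cofiber of the counit is therefore built by extensions and sequential colimits from
\begin{equation}\label{eq:pieces}
\Gamma(F[a])^{\otimes s}[s-a-1],\qquad a\ge0,\ s\ge2.
\end{equation}
These spectra are $(2n+1)$-connective.

If $\Gamma(F)$ is $w$-effective, then so are all $\Gamma(F[a])$ by \eqref{eq:bar}. Hence $F$ is $w$-effective and the spectra \eqref{eq:pieces} are $2w$-effective.

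Conversely, let $L_wF=0$, and suppose that $L_w\Gamma(F)$ is $m$-connective for some $m\ge1$. This holds for $m=1$ by Lemma~\ref{lem:gen}. By \eqref{eq:bar} and the same lemma, $L_w\Gamma(F[a])$ is $(m+a)$-connective. So $L_w$ sends the spectra \eqref{eq:pieces} to $(2m+1)$-connective spectra, and $L_w\Gamma(F)$ is $2m$-connective. Iterating, we get $L_w\Gamma(F)=0$.
\end{proof}

\subsection{Tame Spectra}

\begin{defn}\label{def:tame}
For $w\ge1$, let $\cT_w\subset\SHS$ be the thick subcategory generated by
\begin{itemize}
\item the bounded below $w$-effective spectra, and
\item the sums $\bigoplus_{i\in I}\Sus(T\wedge V_{i+})$, where $(V_i)_{i\in I}$ is a family of smooth affine schemes of bounded dimension.
\end{itemize}
A spectrum is \emph{tame} if it lies in $\cT_w$ for every $w$.
\end{defn}

We allow infinite families in order to obtain bounds which are uniform in $X$. Note that $\cT_{w+1}\subset\cT_w$, and that $\cT_1$ consists of the bounded below $1$-effective spectra. For $b\ge1$, the spectrum $\Sus(T^{\wedge b}\wedge V_+)$ is a shift of a retract of $\Sus(T\wedge(\Gm^{b-1}\times V)_+)$. Checking on generators, we deduce
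\begin{equation}\label{eq:tensor}
\cT_a\otimes\cT_b\subset\cT_{\min(a,b)+1}.
\end{equation}

\begin{lem}\label{lem:geom}
\begin{enumerate}
\item[(1)] Let $V$ be smooth of dimension at most $n$, and let $Z\subset V$ be closed of codimension at least $a\geq 0$. Then $\Sus(V/(V\setminus Z))$ is filtered by at most $n+1$ finite sums of spectra $\Sus(T^{\wedge b}\wedge W_+)$, with $W$ smooth affine, $b\ge a$ and $b+\dim W\le n$.
\item[(2)] If $(Z_i)$ is a family of separated finite type schemes of bounded dimension, then $\bigoplus_i\Sus(T\wedge Z_{i+})$ is tame.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), choose a dense open subset of $Z_{\mathrm{red}}$ which is smooth, affine and has trivial normal bundle. Apply homotopy purity to it, and induct on the dimension of its complement.

For (2), resolution of singularities and Theorem~\ref{bg:cdh} build $\pSus Z$ from smooth schemes of dimension at most $\dim Z$. By induction, the number of cones needed is bounded in terms of $\dim Z$. Now apply (1) with $Z=V$.
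\end{proof}

\begin{prop}\label{prop:conn-tame}
Let $(X_i)$ be a family of pointed $\A^1$-connected smooth varieties of bounded dimension. Then $\bigoplus_i\Sus X_i$ is tame.
\end{prop}
\begin{proof}
The generic point of $X_i$ is motivically homotopic to the base point. This homotopy spreads out to a dense open subset $V_i$. Hence the split epimorphism $\pSus X_i\to\Sus X_i$ vanishes on $\pSus V_i$, and so $\Sus X_i$ is a retract of $\Sus(X_i/V_i)$. Apply Lemma~\ref{lem:geom}(1) with $a=1$.
\end{proof}

\begin{lem}\label{lem:principal}
Let $P\to B$ be a principal $F$-fibration with $\Gamma(F)\in\cT_w$. Then $\Sus P\in\cT_w$ if and only if $\Sus B\in\cT_w$.
\end{lem}
\begin{proof}
The cofiber $C$ of $\Sus P\to\Sus B$ is filtered by $\pSus P\otimes\Gamma(F)^{\otimes s}[s]$, $s\ge1$. The $s$-th term is connective and $s$-effective. So $C\in\cT_1$, and the quotient of $C$ by the terms with $s<w$ lies in $\cT_w$.

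If $\Sus P\in\cT_a$ with $a\le w$, then $C\in\cT_{\min(a+1,w)}$ by \eqref{eq:tensor}. The case $a=w$ gives one implication. The other follows by induction on $a$.
\end{proof}

\section{Symmetric Powers}\label{sec:sym}

In this section we compute $\Gamma(HE)$ for the generators $E$, and deduce that $E\mapsto\Gamma(HE)$ preserves tameness.

\subsection{A Stratification}

\begin{defn}
Let $Y\to S$ be a morphism of separated finite type $k$-schemes. Choose an open immersion $Y\subset\overline Y$ with $\overline Y$ proper over $S$, and put $[Y/S]=\Sus(\overline Y/(\overline Y\setminus Y))$.
\end{defn}

Any two choices of $\overline Y$ are dominated by a third, so $[Y/S]$ is well defined by Theorem~\ref{bg:cdh}. It is connective, being a suspension spectrum. For $Z\subset Y$ closed, there is a cofiber sequence
\begin{equation}\label{eq:loc}
[Z/S]\to[Y/S]\to[(Y\setminus Z)/S].
\end{equation}
Using $\PP^r\times\overline Y$, we get $[(\A^r\times Y)/S]\simeq \Sus T^{\wedge r}\otimes[Y/S]$.

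\begin{lem}\label{lem:strat}
Let $V$ be affine and $q,m\ge1$, and put $S=\Sym^mV$. Then $\Sym^m(\A^q\times V)$ has a finite filtration by closed subsets whose strata are isomorphic over $S$ to $\A^{q+m-1}\times Z$, for $S$-schemes $Z$. The length of the filtration is bounded in terms of $q$, $m$ and $\dim V$.
\end{lem}
\begin{proof}
Put $V'=\A^{q-1}\times V$, and consider $\pi\colon\Sym^m(\A^1\times V')\to\Sym^mV'$. A point of $\Sym^mV'$ with residue field $\kappa$ is a zero-cycle $\sum m_ix_i$ on $V'_\kappa$. There is a surjective morphism
\[
\A^m_\kappa\cong\prod_i\mathrm{Res}_{\kappa(x_i)/\kappa}\Sym^{m_i}(\A^1)\longrightarrow\pi^{-1}\Big(\sum m_ix_i\Big).
\]
It is a closed immersion. To see this, pass to $\bar\kappa$ and choose a function $g$ on $V'$ which is $1$ at one point of the cycle and $0$ at the others. The symmetric functions $\sum_jt_j^a\,g(v_j)$ then restrict to the power sums on the corresponding factor, and these generate its coordinate ring in characteristic zero.

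Thus every reduced fiber of $\pi$ is an affine $m$-space. By spreading out, every reduced closed subscheme of $\Sym^mV'$ has a dense open subset $Z$ whose reduced preimage is $\A^m\times Z$.

Let $S'\subset\Sym^mV'$ be the locus where the $\A^{q-1}$-coordinates sum to zero. Translating by the center of mass gives $\Sym^m(\A^q\times V)\cong\A^{q-1}\times\pi^{-1}(S')$ over $S$. We conclude by stratifying $S'$ as above, in at most $\dim S'+1$ steps.
\end{proof}

\begin{prop}\label{prop:DT}
Let $V$ be smooth affine, $q\ge1$ and $E=\Sus(T^{\wedge q}\wedge V_+)$. Then $\Gamma(HE)$ is filtered by
\[
S_m=[\Sym^m(\A^q\times V)/\Sym^mV],\qquad m\ge1.
\]
The spectrum $S_m$ is $(q+m-1)$-effective and $(q+m-1)$-connective. We have $S_1=E$, and the composite $S_1\to\Gamma(HE)\to HE$ is the unit.
\end{prop}
\begin{proof}
The effectivity and connectivity of $S_m$ follow from Lemma~\ref{lem:strat} and \eqref{eq:loc}.

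Put $Y=\PP^q\times V$ and $\partial=\PP^{q-1}\times V$, so that $Y/\partial\simeq T^{\wedge q}\wedge V_+$. Then $\Loop HE$ is the motivic localization of the presheaf $A=\Z_{tr}(Y)/\Z_{tr}(\partial)$. Let $M\subset A$ be the image of the effective correspondences, and $M_m\subset M$ the image of those of degree at most $m$.

On a connected smooth scheme, an element of $M_m\setminus M_{m-1}$ is an effective correspondence of degree $m$ with no component in $\partial$. By Theorem~\ref{bg:motives}(2), this is a morphism to $\Sym^mY$ which does not factor through the complement $\partial_m$ of $\Sym^m(\A^q\times V)$. Hence $M_m/M_{m-1}=\Sym^mY/\partial_m$, and $\Sus M$ is filtered by the $S_m$. The inclusion $M_1=Y/\partial\to A$ induces the unit.

It remains to show that $\Sus M\to\Sus A$ is an equivalence. Both spectra are $1$-connective: the first by its filtration, the second because $HE$ is. On connected schemes, $M$ is a free commutative monoid with group completion $A$, so $BM\to BA$ is an equivalence. Suppose that the cofiber $C$ of $\Sus M\to\Sus A$ is $a$-connective. By Lemma~\ref{lem:bar}, the zero spectrum is filtered by $C[1]$ and further terms which are $(a+3)$-connective. So $C$ is $(a+1)$-connective. By induction, $C=0$.
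\end{proof}

\subsection{Infinite Loop Spaces of Motives}

\begin{cor}\label{cor:unit}
Let $E$ be $q$-effective with $q\ge1$. Then the fiber of $E\to HE$ is $(q+1)$-effective; in particular, $HE$ is $q$-effective. If $E$ is moreover $1$-connective, then so is this fiber.
\end{cor}
\begin{proof}
Since $H$ preserves colimits, we may assume for the first claim that $E=\Sus(T^{\wedge q}\wedge V_+)$. For the second we may assume the same with $q=1$, by Lemma~\ref{lem:gen}. Factor the unit as $E\to\Gamma(HE)\to HE$.

By Proposition~\ref{prop:DT}, the first map has $(q+1)$-effective and $2$-connective cofiber, and $\Gamma(HE)$ is $q$-effective. By Lemma~\ref{lem:gamma}, the second map has $2q$-effective and $3$-connective cofiber.
\end{proof}

\begin{prop}\label{prop:tame}
If $E$ is tame and $1$-connective, then $\Gamma(HE)$ is tame.
\end{prop}
\begin{proof}
Fix $w$. Let $F$ be $1$-connective and $1$-effective. We claim that
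\begin{equation}\label{eq:shift}
\Gamma(F)\in\cT_w\iff\Gamma(F[1])\in\cT_w.
\end{equation}
The forward implication is Lemma~\ref{lem:principal} with $P=*$. For the converse, $\Gamma(F)\in\cT_1$ by Lemma~\ref{lem:gamma}. Suppose that $\Gamma(F)\in\cT_a$ with $a<w$. By \eqref{eq:bar} and \eqref{eq:tensor}, the cofiber of $\Gamma(F)[1]\to\Gamma(F[1])$ lies in $\cT_{a+1}$. Hence so does $\Gamma(F)$, and the claim follows by induction.

Let $\mathcal K$ be the class of $E\in\cT_1$ such that $\Gamma(HE[a])\in\cT_w$ for some $a$ with $E[a]$ being $1$-connective. By \eqref{eq:shift} and Corollary~\ref{cor:unit}, this then holds for all such $a$. So it suffices to show $\cT_w\subset\mathcal K$.

The class $\mathcal K$ is closed under shifts and retracts. A cofiber sequence $E'\to E\to E''$ of $1$-connective spectra gives a principal $HE'$-fibration $\Loop HE\to\Loop HE''$. Thus $\mathcal K$ is closed under cofibers by Lemma~\ref{lem:principal}, and is thick. It contains the bounded below $w$-effective spectra, by Corollary~\ref{cor:unit} and Lemma~\ref{lem:gamma}.

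Finally, let $E=\bigoplus_{i\in I}\Sus(T\wedge V_{i+})$ with $\dim V_i$ bounded. Apply Proposition~\ref{prop:DT} to finite disjoint unions of the $V_i$ and pass to the filtered colimit. We find that $\Gamma(HE)$ is filtered by connective $m$-effective spectra $S_m$, where $S_m$ is a direct sum indexed by the components of $\Sym^m(\coprod V_i)$. For fixed $m$, Lemma~\ref{lem:strat} filters each summand by a bounded number of spectra $\Sus T^{\wedge m}\otimes[Z/S]$ with $\dim Z$ bounded. So $S_m$ is tame by Lemma~\ref{lem:geom}(2) and \eqref{eq:tensor}. Hence $E\in\mathcal K$.
\end{proof}

\section{The Weight Tower}\label{sec:tower}

Let $X\to B$ be a map of pointed connected motivic spaces, and put $E=\fib(\Sus X\to\Sus B)$. Let $u\colon E\to F$ be a map to a $1$-connective spectrum. Define $P$ as the fiber of
\[
B\to B/X\to\Loop(E[1])\to\Loop(F[1]).
\]
Then $P\to B$ is a principal $F$-fibration, and $P$ is a connected motivic space. The canonical nullhomotopy on $X$ gives a lift $X\to P$. Put $E'=\fib(\Sus X\to\Sus P)$.

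\begin{lem}\label{lem:step}
Suppose that $\Sus B$ is $1$-effective and that $F$ is $w$-effective with $w\ge1$. Then $\Sus P$ is $1$-effective. The map $E'\to E$ factors through $\fib(u)$, and there is a fiber sequence
\[
E'\to\fib(u)\to D
\]
with $D$ being $(w+1)$-effective and $2$-connective.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:gamma}, $\Gamma(F)$ is $w$-effective and $1$-connective. By Lemma~\ref{lem:bar}, $\Sus(B/P)$ is filtered by $\pSus P\otimes\Gamma(F)^{\otimes s}[s]$, $s\ge1$. This gives the first claim.

Consider the composite
\[
\rho\colon\Sus(B/P)\to\Gamma(F[1])\to F[1].
\]
The first map is induced by the equivariant map $P\to*$. So its fiber is filtered by $\Sus P\otimes\Gamma(F)^{\otimes s}[s]$, $s\ge1$, and is $(w+1)$-effective and $3$-connective. The fiber of the second map is $2w$-effective and $4$-connective by Lemma~\ref{lem:gamma}. Hence $D=\fib(\rho)[-1]$ has the stated properties.

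The map $E[1]=\Sus(B/X)\to\Sus(B/P)$ has fiber $E'[1]$. Its composite with $\rho$ is $u[1]$, by the construction of $X\to P$. The fiber sequence of this composite is the one we want.
\end{proof}

\begin{thm}\label{thm:tower}
Let $X$ be a pointed connected motivic space such that $\Sus X$ is $1$-effective. There is a tower $\cdots\to P_1\to P_0=*$ of connected motivic spaces under $X$, natural in $X$, such that for all $j\ge1$:
\begin{enumerate}
\item[(1)] $E_j=\fib(\Sus X\to\Sus P_{j-1})$ is $j$-effective and $1$-connective;
\item[(2)] $P_j$ is the fiber of a map $P_{j-1}\to B_j=\Loop(HE_j[1])$;
\item[(3)] if $\Sus X$ is tame, then so is $E_j$.
\end{enumerate}
\end{thm}
\begin{proof}
We have $E_1=\Sus X$. Given $P_{j-1}$, we obtain $P_j$ from the construction above, with $u$ the unit $E_j\to HE_j$. By Corollary~\ref{cor:unit}, $HE_j$ is $j$-effective, and $\fib(u)$ is $(j+1)$-effective and $1$-connective. By Lemma~\ref{lem:step}, $\Sus P_j$ is $1$-effective, and $E_{j+1}$ is $(j+1)$-effective and $1$-connective.

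Suppose that $\Sus X$ and $\Sus P_{j-1}$ are tame. Then so is $E_j$, hence $\Gamma(HE_j)$ by Proposition~\ref{prop:tame}, and hence $\Sus P_j$ by Lemma~\ref{lem:principal}. This proves (3).
\end{proof}

\section{Stable Comparison Results}\label{sec:stable}

For $E\in\SHS$, let $H_\et E$ be the \'etale hypersheafification of $HE$, and put
\[
D_p(E)=\fib(HE/p\to H_\et E/p).
\]
By Theorem~\ref{bg:rigid}, $H_\et E/p$ is pulled back from the small \'etale site of $k$. We write $h(E)$ for the corresponding complex of Galois modules. As $\cd(k)<\infty$, the functor $E\mapsto D_p(E)(U)$ preserves colimits.

\begin{prop}\label{prop:defect}
Fix $c\ge0$. Let $p$ be any prime and $U$ any smooth scheme with $c(U)\le c$.
\begin{enumerate}
\item[(1)] If $V$ is smooth of dimension at most $n$, then $D_p(\pSus V)(U)$ is $(n-2)$-truncated.
\item[(2)] If $E$ is $c$-effective, then $D_p(E)(U)=0$.
\item[(3)] If $E$ is tame, then $D_p(E)(U)$ is $N$-truncated for some $N$ depending only on $E$ and $c$.
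\end{enumerate}
\end{prop}
\begin{proof}
Let $E=\Sus(T^{\wedge a}\wedge Z_+)$ with $Z$ smooth, projective and connected of dimension $e$. Put $b=a+e$. By duality,
\[
(HE/p)(U)=R\Gamma_{\mathrm{Zar}}(U\times Z,\Z/p(b))[2b].
\]
This maps to $R\Gamma_\et(U\times Z,\mu_p^{\otimes b})[2b]$. By Theorem~\ref{bg:BL}, the fiber of this map is
\begin{equation}\label{eq:error}
R\Gamma_{\mathrm{Zar}}(U\times Z,\tau^{>b}R\alpha_*\mu_p^{\otimes b})[2b-1].
\end{equation}
The spectrum \eqref{eq:error} is $(b-2)$-truncated. It vanishes if $a\ge c(U)$, since $R^i\alpha_*\mu_p^{\otimes b}$ vanishes on $U\times Z$ for $i>c(U)+e$.

The functor $U\mapsto R\Gamma_\et(U\times Z,\mu_p^{\otimes b})[2b]$ is an \'etale hypersheaf, pulled back from $k$ by proper base change. It has the same stalk at $\bar k$ as $HE/p$, because $R^i\alpha_*\mu_p^{\otimes b}$ vanishes on $Z_{\bar k}$ for $i>e$. So it equals $H_\et E/p$, and \eqref{eq:error} is $D_p(E)(U)$.

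Now embed a smooth affine $V$ as a dense open subset of a smooth projective scheme, and use Lemma~\ref{lem:geom}(1). By induction on the dimension, for any smooth $V$ the spectrum $\pSus V$ is built by extensions and fibers from spectra $\Sus(T^{\wedge a}\wedge Z_+)$ with $Z$ smooth projective and $a+\dim Z\le\dim V$. This proves (1). It also shows that the $\Sus(T^{\wedge a}\wedge Z_+)$ with $a\ge c$ generate the $c$-effective spectra, which proves (2).

The spectra satisfying the conclusion of (3) form a thick subcategory. By (1) and (2), it contains the generators of $\cT_{\max(c,1)}$.
\end{proof}

Next, we show that high effectivity implies high connectivity modulo $p$.

\begin{prop}\label{prop:conn}
Let $E$ be connective and $w$-effective. Then $h(E)$ is $w$-connective. If $w\ge\max(c,2)$ and $K$ is the function field of a connected $U$ with $c(U)\le c$, then $(E/p)(K)$ is $(w-c-1)$-connective.
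\end{prop}
\begin{proof}
By Lemma~\ref{lem:gen}, we may assume that $E=\Sus W$ with $W=\Gm^{\wedge w}\wedge V_+$. Then $h(E)$ computes the reduced \'etale homology of $W_{\bar k}$, so it is $w$-connective. By Proposition~\ref{prop:defect}(2),
\begin{equation}\label{eq:Hconn}
(HE/p)(K)=R\Gamma_\et(K,h(E))\quad\text{is $(w-c)$-connective.}
\end{equation}

Let $\cE$ be the $T$-suspension spectrum of $W$. The proof of Lemma~\ref{lem:gen} also works for $T$-spectra. It shows that the slice $s_q\cE$ is generated under colimits and extensions by $T$-suspension spectra of spaces $\Gm^{\wedge q}\wedge V'_+$. Moreover, $s_q\cE$ vanishes for $q<w$ and is a retract of $H\Z\otimes s_q\cE$. So by \eqref{eq:Hconn} and Theorem~\ref{bg:slices}(1), every $(s_q\cE/p)(K)$ is $(w-c)$-connective. By Levine's convergence theorem, Theorem~\ref{bg:slices}(2), the same is true of $(\cE/p)(K)$.

It remains to compare $E$ with $\cE$. Let $n\ge w$, and put $W_r=T^{\wedge r}\wedge S^n\wedge W$. By Theorem~\ref{bg:freud}, the fiber of $W_r\to\Omega_TW_{r+1}$ is $(n+w+2r-1)$-connective. Applying $\Omega_T^r$ lowers connectivity by at most $r$. Hence $W_0\to\colim_r\Omega_T^rW_r$ is an isomorphism on homotopy sheaves in degrees at most $n+w-2$. Letting $n$ grow, we get $\pi_iE\cong\pi_i\cE$ for $i\le w-2$, and the same modulo $p$. Thus $\pi_i(E/p)(K)=0$ for $i\le w-c-2$.
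\end{proof}

\begin{cor}\label{cor:conn}
Let $F$ be $1$-connective and $w$-effective with $w\ge\max(c,2)$, and let $c(U)\le c$. Then $F^\wedge_p(U)$ is $(w-2c)$-connective. Moreover, the stalks of $\Loop F$ on $U_{\mathrm{Nis}}$ have no reduced $\Fp$-homology in degrees below $w-c$.
\end{cor}
\begin{proof}
The homotopy sheaves of $F/p$ inject into their generic stalks. By Proposition~\ref{prop:conn}, $F/p$ is therefore $(w-c)$-connective on $U_{\mathrm{Nis}}$. This site has cohomological dimension at most $c$, so $(F/p)(U)$ is $(w-2c)$-connective.

Both claims now follow, since the $p$-completion of an ordinary spectrum $A$ is as connective as $A/p$, and $\Loop A\to\Loop(A^\wedge_p)$ is an $\Fp$-homology isomorphism for $1$-connective $A$.
\end{proof}

\section{Completions via the Weight Tower}\label{sec:conv}

In this section, $X$ is a pointed connected motivic space such that $\Sus X$ is $1$-effective. We keep the notation of Theorem~\ref{thm:tower}. All $p$-completions are taken in Nisnevich sheaves, see Theorem~\ref{bg:mattis}. By that theorem and induction, $P_j$ and $(P_j)^\wedge_p$ are nilpotent, and
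\begin{equation}\label{eq:completed}
(P_j)^\wedge_p=\tau_{\ge1}\fib\big((P_{j-1})^\wedge_p\to(B_j)^\wedge_p\big),\qquad (B_j)^\wedge_p=\tau_{\ge1}\Loop\big((HE_j[1])^\wedge_p\big).
\end{equation}

\begin{defn}\label{def:hat}
We define $\widehat X=\lim_j(P_j)^\wedge_p$.
\end{defn}

\begin{lem}\label{lem:stab}
Fix $c$ and $n$. For large $j$ and all $U$ with $c(U)\le c$, the map $\widehat X\to(P_j)^\wedge_p$ has $n$-connective fibers on all stalks of $U_{\mathrm{Nis}}$.
\end{lem}
\begin{proof}
Let $j>2c+2$. By Corollary~\ref{cor:conn}, the sections of $(HE_j)^\wedge_p$ on any $U'$ \'etale over $U$ are $(j-2c)$-connective. So on $U_{\mathrm{Nis}}$ both connected covers in \eqref{eq:completed} can be omitted, and $(P_j)^\wedge_p(U')\to(P_{j-1})^\wedge_p(U')$ has $(j-2c)$-connective fibers. The Milnor sequence gives the claim for sections on every $U'$, and hence for stalks.
\end{proof}

\begin{lem}\label{lem:homology}
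Suppose that $X$ is nilpotent. Let $c(U)\le c$ and $j\ge\max(c,2)$. Then $X\to P_j$ induces isomorphisms on $H_a(-;\Fp)$ for $a\le j-c$, on all stalks of $U_{\mathrm{Nis}}$.
\end{lem}
\begin{proof}
Starting from $R_0=P_j$, iterate the construction of Section~\ref{sec:tower} with $u$ the identity. We obtain a tower $(R_i)$ under $X$. Put $F_i=\fib(\Sus X\to\Sus R_i)$. By Lemma~\ref{lem:step}, every $F_i$ is $(j+1)$-effective and $1$-connective, and the maps $F_{i+1}\to F_i$ are null.

The map $R_{i+1}\to R_i$ is a principal $F_i$-fibration. By Corollary~\ref{cor:conn} and the Serre spectral sequence, $R_i\to P_j$ is an isomorphism on $H_a$ of the stalks for $a\le j-c$.

Consider the class of pointed motivic spaces $Z$ for which
\[
\colim_i\Map_*(R_i,Z)\to\Map_*(X,Z)
\]
is an equivalence. It contains $\Loop F$ for every $F\in\SHS$, because the maps $F_{i+1}\to F_i$ are null. It is also closed under finite limits. So it contains all truncated nilpotent motivic spaces, by Theorem~\ref{bg:mattis}(4). We apply this to $\tau_{\le j}X$ and $\tau_{\le j}P_j$. For some $i$, we obtain maps
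\[
X\to R_i\to\tau_{\le j}X\to\tau_{\le j}P_j
\]
such that both composites of two consecutive maps are the canonical ones. These two composites are isomorphisms on $H_a$ of the stalks for $a\le j-c$. Hence so are all three maps.
\end{proof}

\begin{thm}\label{thm:conv}
Suppose that $X$ is nilpotent. Then $\widehat X\simeq X^\wedge_p$. Moreover, for all $U\in\Sm$, $f\in X(U)$ and $i\ge3$ we have
\[
\pi_i(X(U),f;\Z/p^r)\cong\pi_i(\widehat X(U),f;\Z/p^r).
\]
\end{thm}
\begin{proof}
The sheaf $\widehat X$ is a limit of $p$-complete sheaves, so it is $p$-complete. On any given stalk, the maps $X\to(P_j)^\wedge_p$ and $\widehat X\to(P_j)^\wedge_p$ are $\Fp$-homology isomorphisms in a range which grows with $j$, by Lemmas~\ref{lem:homology} and~\ref{lem:stab}. So $X\to\widehat X$ is a $p$-equivalence.

By Lemma~\ref{lem:stab}, the stalks of $\widehat X$ are nilpotent. An $\Fp$-homology isomorphism of nilpotent anima is an isomorphism on $\pi_i(-;\Z/p^r)$ for $i\ge3$. Thus the sheaves on $U_{\mathrm{Nis}}$ of pointed maps from $S^2\cup_{p^r}e^3$ to $(X,f)$ and to $(\widehat X,f)$ have the same stalks. As $U_{\mathrm{Nis}}$ is hypercomplete, they have the same global sections.
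\end{proof}

\section{Comparison with the \'Etale Homotopy Type}\label{sec:etale}

\subsection{The \'Etale Homotopy Type of the Tower}

An anima is \emph{$p$-finite} if it is truncated, has finitely many components, and its homotopy groups are finite $p$-groups. Let $\cF_k$ be the category of sheaves on the small \'etale site of $k$ which become constant and $p$-finite over a finite extension. It has finite limits. We regard $F\in\cF_k$ as the sheaf $V\mapsto\Gamma(V_\et,F)$ on $\Sm$. This is a motivic space, by homotopy invariance of \'etale cohomology.

\begin{defn}\label{def:et}
For a motivic space $Y$, let $\Pi(Y)\in\mathrm{Pro}(\cF_k)$ be the object corepresenting $F\mapsto\Map(Y,F)$. Let $|\Pi(Y)|$ be its stalk at $\bar k$, a pro-$p$ anima. Let $Y_\et$ be the limit of $\Pi(Y)$, formed in sheaves on $\Sm$.
\end{defn}

There is a natural map $Y\to Y_\et$. For a smooth variety $X$ we have $\Map(X,F)=\Gamma(X_\et,F)$. So $\Pi(X)$ is the pro-$p$ \'etale homotopy type of $X_{\bar k}$ with its Galois action, and $X_\et(k)$ is its space of continuous homotopy fixed points.

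The functors from $\mathrm{Pro}(\cF_k)$ to sheaves and to pro-$p$ anima both preserve finite limits and cofiltered limits. The second one is conservative. Indeed, for $\Pi\in\mathrm{Pro}(\cF_k)$ and $F\in\cF_k$, the assignment $k'\mapsto\Map(\Pi_{k'},F_{k'})$ is a truncated sheaf with stalk $\Map(|\Pi|,|F|)$.

We call $\pi_*h(\pSus Y)$ the \emph{\'etale homology} of $Y$, and say that it is \emph{finite} if it is finite in each degree. We call $Y$ \emph{rigid} if the \'etale sheaves associated with $H_i(Y(-);\Fp)$ are pulled back from $k$.

\begin{lem}\label{lem:cohom}
\begin{enumerate}
\item[(1)] If the \'etale homology of $Y$ is finite, then $H^*(|\Pi(Y)|;\Fp)$ is its dual.
\item[(2)] If $Y$ is rigid, then its \'etale homology is $H_*(Y(\bar k);\Fp)$.
\item[(3)] If both hypotheses hold, then $|\Pi(Y)|$ is the pro-$p$ completion of $Y(\bar k)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $k'/k$ finite, the pushforward of $K(\Fp,n)$ from $k'$ to $k$ lies in $\cF_k$. Mapping into these objects gives
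\[
H^*(|\Pi(Y)|;\Fp)=\colim_{k'}H^*_\et(Y_{k'},\Fp)=\colim_{k'}\mathrm{Ext}^*_{G_{k'}}(h(\pSus Y),\Fp),
\]
where we used Theorem~\ref{bg:rigid}. As $h(\pSus Y)$ is connective with finite homology groups, the last colimit is the dual of its homology.

(2) The \'etale sheaf of $\Fp$-chains on $Y$ is pulled back from a complex of Galois modules, with stalk $C_*(Y(\bar k);\Fp)$. This complex corepresents $A\mapsto R\Gamma_\et(Y,A)$. So does $h(\pSus Y)$, by Theorem~\ref{bg:rigid}.

(3) By (1) and (2), the map $Y(\bar k)\to|\Pi(Y)|$ is an isomorphism on $\Fp$-cohomology. Apply Theorem~\ref{bg:prop}.
\end{proof}

\begin{prop}\label{prop:ettower}
Let $X$ be as in Theorem~\ref{thm:tower}, with finite \'etale homology. Then
\[
(B_j)_\et\simeq\Loop\big((H_\et E_j[1])^\wedge_p\big),\qquad (P_j)_\et\simeq\fib\big((P_{j-1})_\et\to(B_j)_\et\big),
\]
and $X_\et\simeq\lim_j(P_j)_\et$.
\end{prop}
\begin{proof}
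We first show by induction that $B_j$ and $P_j$ are rigid with finite \'etale homology. If this holds for $P_{j-1}$, then $h(E_j)$ has finite homology groups, by the definition of $E_j$. The $\Fp$-homology of a connected infinite loop space depends only on the $p$-completion of the spectrum. Since $H_\et E_j/p$ is pulled back from $k$, the sheaves $\Loop HE_j$ and $B_j$ are therefore rigid, and their values at $\bar k$ have finite homology groups. The same follows for $P_j$ from the Serre spectral sequence on stalks. Lemma~\ref{lem:cohom}(2) completes the induction.

By Lemma~\ref{lem:cohom}(3), the sequence $|\Pi(P_j)|\to|\Pi(P_{j-1})|\to|\Pi(B_j)|$ is the pro-$p$ completion of the fiber sequence $P_j(\bar k)\to P_{j-1}(\bar k)\to B_j(\bar k)$. The base is simply connected, so the completed sequence is a fiber sequence by Theorem~\ref{bg:prop}. By conservativity, we get a fiber sequence in $\mathrm{Pro}(\cF_k)$. This proves the second formula.

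The sheaves $\Loop\tau_{\le n}(H_\et E_j[1]/p^r)$ lie in $\cF_k$ and receive compatible maps from $B_j$. Their stalks form the pro-$p$ completion of $B_j(\bar k)$, since $(HE_j)(\bar k)$ is a complex of abelian groups with finite homology modulo $p$. So this pro-object is $\Pi(B_j)$. Its limit is given by the first formula, since Postnikov towers converge by finiteness of the cohomological dimension.

Finally, $h(E_{j+1})$ is $(j+2)$-connective by Proposition~\ref{prop:conn}. By Lemma~\ref{lem:cohom}(1), the map $|\Pi(X)|\to\lim_j|\Pi(P_j)|$ is an isomorphism on cohomology. Hence $\Pi(X)\simeq\lim_j\Pi(P_j)$.
\end{proof}

In particular, the sheaves $(B_j)_\et$ and $(P_j)_\et$ are $p$-complete. So we obtain compatible maps $(P_j)^\wedge_p\to(P_j)_\et$, and in the limit a factorization $X\to\widehat X\to X_\et$.

\subsection{The Comparison Theorem}

\begin{thm}\label{thm:LQ}
Let $X$ be a pointed connected motivic space with finite \'etale homology, such that $\Sus X$ is tame. For every $c$ there is an $N$, independent of $p$, such that $\widehat X(U)\to X_\et(U)$ is $N$-truncated whenever $c(U)\le c$. More precisely, any $N\ge-1$ works for which $D_p(E_j)(U)$ is $N$-truncated for all $1\le j<c$.
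\end{thm}
\begin{proof}
The $E_j$ are tame by Theorem~\ref{thm:tower}, so such an $N$ exists by Proposition~\ref{prop:defect}(3). For $j\ge c$ we have $D_p(E_j)(U)=0$ by Proposition~\ref{prop:defect}(2).

The fiber of $(HE_j)^\wedge_p(U)\to(H_\et E_j)^\wedge_p(U)$ is a limit of iterated extensions of $D_p(E_j)(U)$. So it is $N$-truncated for every $j$. The connected cover of a sheaf is an inclusion of components on sections. By \eqref{eq:completed} and Proposition~\ref{prop:ettower}, the map
\[
\beta\colon(B_j)^\wedge_p(U)\to(B_j)_\et(U)
\]
is therefore $(N+1)$-truncated.

Suppose by induction that $\alpha\colon(P_{j-1})^\wedge_p(U)\to(P_{j-1})_\et(U)$ is $N$-truncated. Omitting $U$ from the notation, the corresponding map for $P_j$ factors as
\[
(P_j)^\wedge_p\to\fib\big((P_{j-1})^\wedge_p\to(B_j)^\wedge_p\big)\to\fib\big((P_{j-1})^\wedge_p\to(B_j)_\et\big)\to(P_j)_\et.
\]
The first map is an inclusion of components. The second is a base change of $*\to\fib(\beta)$, and the third is a base change of $\alpha$. All three are $N$-truncated. We conclude by passing to the limit over $j$, since $N$-truncated maps are closed under limits.
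\end{proof}

\begin{cor}\label{cor:uniform}
For pointed $\A^1$-connected smooth varieties $X$ of dimension at most $n$, the integer $N$ can be chosen to depend only on $k$, $n$ and $c$. One can take $N=-1$ if $c\le1$, and $N=\max(n-2,-1)$ if $c\le2$.
\end{cor}
\begin{proof}
Such an $X$ has finite \'etale homology, and $\Sus X$ is tame. Let $Y$ be the wedge of all these varieties. Then $\Sus Y$ is tame by Proposition~\ref{prop:conn-tame}, and so are the $E_j(Y)$ by Theorem~\ref{thm:tower}. By naturality, $E_j(X)$ is a retract of $E_j(Y)$. So the bounds given by Proposition~\ref{prop:defect}(3) for the $E_j(Y)$ with $j<c$ work for every $X$.

If $c\le1$, the condition in Theorem~\ref{thm:LQ} is empty. If $c=2$, it only concerns $E_1=\Sus X$, and we use Proposition~\ref{prop:defect}(1).
\end{proof}

\begin{rmk}
Theorem~\ref{thm:LQ} also applies to $BGL=\colim_n\mathrm{Gr}(n,2n)$, since the cofiber of $\mathrm{Gr}(n,2n)\to\mathrm{Gr}(n+1,2n+2)$ is $(n+1)$-effective by purity. This is the classical case, with an inexplicit range.

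Effectivity cannot be dropped. Let $X$ be the constant sheaf $S^2$ over $k=\C((t))$. Then $X^\wedge_p(k)=(S^2)^\wedge_p$, while $X_\et(k)$ is its free loop space. Their homotopy groups differ in infinitely many degrees.
\end{rmk}

\subsection{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:oka}]
By the comparison theorem of Artin and Mazur \cite[Theorem 12.9]{AM}, we have $X_\et(U)=\Map(U(\C),X(\C)^\wedge_p)$, and $X(U)\to X_\et(U)$ factors through complex realization. Here $X(\C)$ is simply connected. Indeed, as in Proposition~\ref{prop:conn-tame}, some dense open $V\subset X$ is nullhomotopic in $X$, and $\pi_1V(\C)\to\pi_1X(\C)$ is surjective.

Since $U(\C)$ has the homotopy type of a finite complex, completing the target does not change $\pi_i(-;\Z/p^r)$ of the mapping space for $i\ge3$. Now apply Theorem~\ref{thm:main}(3) to each prime dividing $m$, noting that $N$ is independent of $p$.
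\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
It suffices to show that $\pi_i(X(k);\Z/p)$ is finite for all primes $p$ and all $i\ge\max(\dim X,3)$. By Theorem~\ref{thm:conv} and Lemma~\ref{lem:stab}, this group equals $\pi_i(P_j(k);\Z/p)$ for large $j$. So it is enough that the groups $\pi_i(HE_a/p)(k)$ are finite for all $a$.

We have $\cd(k)=2$. By Proposition~\ref{prop:defect}(1) for $a=1$, and (2) for $a\ge2$, these groups equal $\pi_iR\Gamma(G_k,h(E_a))$. The homology groups of $h(E_a)$ are finite by the proof of Proposition~\ref{prop:ettower}. We conclude because finite Galois modules over $k$ have finite cohomology.
\end{proof}

\appendix
\section{Background Material}\label{app}

We state the results from the literature which are used above. As before, $k$ has characteristic zero and finite cohomological dimension.

\subsection{$S^1$-Spectra and Motives}

\begin{thm}[Morel \cite{Mor05,Mor12}]\label{bg:morel}
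The standard t-structure on Nisnevich sheaves of spectra restricts to $\SHS$, and motivic localization preserves connective spectra. In particular, $\Sus$ and $\otimes$ preserve connectivity. The functor $\underline{\mathrm{Hom}}(\Gm,-)$ is t-exact, and preserves the connectivity of connected motivic spaces. Sections of the homotopy sheaves of an object of $\SHS$ on a connected smooth scheme inject into the generic stalk.
\end{thm}

\begin{thm}[Voevodsky {\cite[Section 4]{Voe10}}]\label{bg:cdh}
The functor $Z\mapsto\pSus Z\in\SHS$ sends abstract blow-up squares of finite type $k$-schemes to pushouts.
\end{thm}

Indeed, blow-up squares with smooth centers become pushouts after one simplicial suspension. So objects of $\SHS$ are sheaves for the topology generated by these squares and the Nisnevich topology. By resolution of singularities, such sheaves are the same as cdh sheaves on all finite type schemes.

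\begin{thm}\label{bg:motives}
\begin{enumerate}
\item[(1)] The functor $H$ preserves colimits and connectivity. For a closed pair $\partial\subset Y$ of smooth schemes, $\Loop H\Sus(Y/\partial)$ is the motivic localization of $\Z_{tr}(Y)/\Z_{tr}(\partial)$ \cite[Lecture 14]{MVW}.
\item[(2)] For $Y$ quasi-projective and $V$ smooth and connected, effective finite correspondences of degree $m$ from $V$ to $Y$ correspond naturally to morphisms $V\to\Sym^mY$ \cite[Theorem 6.8]{SV}.
\item[(3)] For $Z$ smooth projective of pure dimension $e$ and $a\ge 0$, the motive $M(Z)(a)[2a]$ represents $U\mapsto R\Gamma_{\mathrm{Zar}}(U\times Z,\Z(a+e))[2a+2e]$ \cite[Theorem 16.24]{MVW}.
\end{enumerate}
\end{thm}

\begin{thm}[Suslin--Voevodsky \cite{SV}, see {\cite[Theorems 7.20 and 9.35]{MVW}}]\label{bg:rigid}
For $E\in\SHS$, the \'etale sheaf $H_\et E/p$ is pulled back from a complex $h(E)$ of discrete $\Fp[G_k]$-modules. For a sheaf $Y$ and a bounded complex $A$ of such modules, $R\mathrm{Hom}_{G_k}(h(\pSus Y),A)\simeq R\Gamma_\et(Y,A)$. For a smooth scheme $V$, the homology of $h(\pSus V)$ is dual to $H^*_\et(V_{\bar k},\Fp)$.
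\end{thm}

\begin{thm}[Rost--Voevodsky \cite{Voe11}, Bloch--Ogus \cite{BO}]\label{bg:BL}
Let $\alpha$ be the map from the \'etale to the Zariski site of a connected smooth scheme. Then $\Z/p(b)\simeq\tau^{\le b}R\alpha_*\mu_p^{\otimes b}$. The sheaves $R^i\alpha_*\mu_p^{\otimes b}$ vanish for $i$ above the cohomological dimension of the function field.
\end{thm}

\subsection{$T$-Stabilization}

\begin{thm}[Asok--Bachmann--Hopkins]\label{bg:freud}
Let $W=S^n\wedge\Gm^{\wedge w}\wedge V_+$ with $n\ge w\ge2$. Then the fiber of $W\to\Omega_T\Sigma_TW$ is $(n+w-1)$-connective.
\end{thm}

This is a special case of \cite[Theorem 1]{ABH23}, which shows that the fiber is weakly $S^{n+3w-1,2w}$-cellular.

\begin{thm}\label{bg:slices}
\begin{enumerate}
\item[(1)] The slices of a $T$-spectrum are modules over $H\Z$ \cite{Voe04,Pel}. For a pointed motivic space $W$, the $S^1$-spectrum underlying $H\Z\otimes\Sigma_T^\infty W$ is $H\Sus W$ \cite{RO08}, \cite[Theorem 16.25]{MVW}.
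\item[(2)] (Levine \cite[Theorem 7.3]{Lev13}.) Let $\cE$ be a compact $T$-spectrum, $K/k$ a finitely generated extension and $i\in\Z$. Then $\pi_i(f_q\cE)(K)\to\pi_i(\cE)(K)$ is zero for large $q$, where $f_q$ denotes the $q$-effective cover.
\end{enumerate}
\end{thm}

\subsection{Completions}

\begin{thm}[Mattis \cite{Mat24}]\label{bg:mattis}
There is a $p$-completion functor on Nisnevich sheaves, which is the localization at the maps inducing $\Fp$-homology isomorphisms on stalks. It has the following properties.
\begin{enumerate}
\item[(1)] Limits of $p$-complete sheaves, and infinite loop sheaves of $p$-complete spectra, are $p$-complete.
\item[(2)] For $1$-connective $F$, we have $(\Loop F)^\wedge_p\simeq\tau_{\ge1}\Loop(F^\wedge_p)$.
\item[(3)] Let $f\colon Y\to Z$ be a map of nilpotent sheaves with nilpotent completions. Then $\tau_{\ge1}\fib(f)$ is nilpotent, and its completion is the nilpotent sheaf $\tau_{\ge1}\fib(f^\wedge_p)$.
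\item[(4)] A motivic space is nilpotent if and only if its underlying sheaf is. In this case, its completion as a sheaf agrees with its completion as a connected motivic space. Its Postnikov truncations are built from finitely many principal fibrations classified by maps to spaces $K(A,n)$ with $A$ strictly $\A^1$-invariant \cite[Theorem 3.3.13]{AFH}.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite{Lur}, \cite{Dwy}}]\label{bg:prop}
A map of pro-$p$ anima is an equivalence if and only if it is an isomorphism on continuous $\Fp$-cohomology. Pro-$p$ completion preserves a fiber sequence $F\to Y\to B$ of anima with degreewise finite $\Fp$-homology if $B$ is simply connected.
\end{thm}

The second statement holds because the Eilenberg--Moore formula computes the cochains of both $F$ and the fiber of the completed map.

\end{document}
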